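\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{ex}[definition]{Example}
\newtheorem*{ex*}{Example}
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
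\newcommand{\fU}{\mathfrak{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\newcommand{\claim}[1]{\par\smallskip\noindent\underline{Claim:} \emph{#1}\par\smallskip}
\newcommand{\claimend}{\hfill$\bigtriangleup$\par\smallskip}

\begin{document}

\begin{center}
{\Large\bf Rationality of residues\\[3pt] of singular foliations and singular subalgebroids}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Baum and Bott conjectured in 1972 that the residues of a singular holomorphic foliation of codimension $q$ are rational in degree larger than $q+1$. We prove that the residues of an algebraic foliation take rational values on algebraic classes in every degree larger than $2q$, with no hypothesis on the singularities. In particular, the conjecture holds in top degree on projective manifolds whenever the leaves have more than half the ambient dimension. We also prove a rationality theorem for singular subalgebroids acting on vector bundles of arbitrary rank, in degree larger than $2q+1$. Both bounds are optimal. The proof is by reduction modulo $p$, and uses no resolution of singularities of foliations.
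\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Singular foliations, and more generally the singular subalgebroids introduced by Zambon \cite{Z}, are involutive modules whose rank is allowed to drop. Their holonomy groupoids \cite{AS,Z} describe how they degenerate. A much older invariant measures the degeneration by numbers: the characteristic classes of high degree concentrate on the singular set, and each compact component of that set carries a \emph{residue} \cite{BB}.

Residues are defined by integrating curvature forms, and in the lowest degree they take arbitrary complex values. Baum and Bott conjectured that in all higher degrees they are rational. In this paper we work in the algebraic category and determine exactly the degrees in which the numbers produced by residues are always rational.

\subsection*{Residues}

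Let $M$ be a smooth quasi-projective complex variety of dimension $n$, and $A$ an algebraic Lie algebroid over $M$. In this setting a {\bf singular subalgebroid} is a coherent involutive subsheaf $\cB\subset A$. Let $Z\ne M$ be a compact algebraic subset. We say that $\cB$ is {\bf free of codimension $q$ off $Z$} if, over $M\setminus Z$, the anchor maps $\cB$ isomorphically onto a subbundle of $TM$ of corank $q$.

In that case, let $E$ be a representation of $A$, and let $\varphi\in\QQ[c_1,c_2,\dots]$ be homogeneous of degree $l$ with $q<l\le n$. The class $\varphi(E)$ localizes to a residue
$$\Res_\varphi(E,Z)\in H_{2n-2l}(Z,\CC).$$
Its {\bf numerical values} are its pairings with the classes of algebraic cycles in $H^{2n-2l}(M,\QQ)$. For $l=n$ the residue at a connected $Z$ is itself a number. Two cases should be kept in mind.

\begin{ex*}[Singular foliations]
Let $\cF\subset TM$ be a saturated singular foliation and $Z$ a compact connected component of its singular set. With the normal sheaf $TM/\cF$ in the role of $E$, one obtains the Baum--Bott residue $\Res_\varphi(\cF,Z)$.
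\end{ex*}

\begin{ex*}[Flat connections with poles]
A flat connection on $E$ with poles along $Z$ defines a singular subalgebroid of the Atiyah algebroid of $E$, with $q=0$.
\end{ex*}

\subsection*{Main results}

\begin{thmx}\label{thmx:A}
Let $\cF$ be an algebraic singular foliation of codimension $q\geq1$ on $M$, and $Z$ a compact connected component of its singular set. If $\deg\varphi>2q$, then all numerical values of $\Res_\varphi(\cF,Z)$ are rational.
\end{thmx}

Nothing is assumed about the dimension or the smoothness of $Z$, or about the local structure of $\cF$. The theorem rests on the method that proves the following statement, which involves no bound on the rank of $E$.

\begin{thmx}\label{thmx:B}
Let $\cB\subset A$ be a singular subalgebroid which is free of codimension $q$ off $Z$, and let $E$ be a representation of $A$. The numerical values of $\Res_\varphi(E,Z)$ are
\begin{itemize}
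\item[1)] algebraic numbers, if $\deg\varphi>q+1$;
\item[2)] rational numbers, if $\deg\varphi>2q+1$.
\end{itemize}
\end{thmx}

Part 1) is an easy consequence of rigidity, and holds for Baum--Bott residues too. The examples of \S\ref{subsec:examples} show that rationality fails in every degree not covered by Theorem \ref{thmx:A} or by part 2) of Theorem \ref{thmx:B}, respectively. Since holomorphic foliations on projective manifolds are algebraic, we obtain:

\begin{cor*}
Let $1\le k<n$. The Baum--Bott residues of degree $n$ are rational, for all holomorphic foliations with $k$-dimensional leaves on projective $n$-folds, if and only if $k>n/2$.
\end{cor*}

These results have two limits. They concern algebraic foliations, not arbitrary holomorphic germs along $Z$. And for $\deg\varphi<n$ they say nothing about the pairing of a residue with non-algebraic cohomology classes.

\subsection*{The Baum--Bott rationality conjecture}

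Baum and Bott proved that residues of degree larger than $q+1$ are constant under deformations. This led them to the following statement.

\begin{conj*}[{\cite{BB}}]
Let $Z$ be a compact connected component of the singular set of a holomorphic foliation of codimension $q$. If $\varphi$ has rational coefficients and $\deg\varphi>q+1$, then $\Res_\varphi(\cF,Z)\in H_*(Z,\QQ)$.
\end{conj*}

The earlier positive results known to us require hypotheses on the foliation. Suwa \cite{Su} treats certain classes for foliations with locally free conormal sheaf. Sert\"oz \cite{Se} and Brasselet--Suwa \cite{BS} compare residues with those of the Nash modification, an idea we use in Lemma \ref{lem:nash}. Brasselet--Corr\^ea--Louren\c{c}o \cite{BCL} obtain a partial result for flags of foliations. Recently Corr\^ea--Seade \cite{CoSe} proved the conjecture for singular components satisfying conditions on their transverse analytic envelopes. See also \cite{CoSu,Ba} for recent work on residues.

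There is also a soft argument, a form of the product formula of Cheeger--Simons \cite{CS}, which applies when $\varphi$ is a product of two factors of degree larger than $q$ (Remark \ref{rem:product}). For foliations it covers $\deg\varphi>3q$. It never applies in the critical degree $2q+1$, nor to the Chern character of a bundle of large rank, in any degree.

\subsection*{Katz's arithmetic approach to monodromy}

Katz \cite{K1} proved that the exponents of a Gauss--Manin connection are rational by showing that they lie in $\FF_p$ modulo almost every prime $p$. We follow the same plan. It requires three facts in characteristic $p$.

\begin{itemize}
\item A bundle with a flat partial connection acquires an invariant flag on a generically finite cover of degree prime to $p$ (\S\ref{subsec:flags}). For one derivation this is part of van der Put's theory \cite{vdP}. It reduces the problem to line bundles without raising the codimension. The cover, however, is singular and need not lift to characteristic zero.
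\item On such a singular variety, the residue of a product of at least $2q+2$ first Chern classes is fixed by the Cartier operator (Theorem \ref{thm:lines}). This is the main new step. We construct a model of the de Rham complex on which the $p$-curvature makes the leaf directions act by derivations. A nonzero obstruction would have to involve all these directions, and Bott's vanishing theorem allows it too few.
\item For the normal bundle, the line bundles of the flag are represented modulo $p$ by invariant divisors (\S\ref{subsec:divisors}). This gains the last degree. In codimension one, the use of $p$-th powers to produce such divisors goes back to \cite{CLLPT}.
\end{itemize}

\noindent{\bf Conventions:} Varieties are irreducible and defined over an algebraically closed field $\Bbbk$. Subvarieties are closed. We write $s_j=j!\,\mathrm{ch}_j$ for the $j$-th power sum of the Chern roots. \v{C}ech cochains are multiplied by the cup product, with Koszul signs, and $\check\delta$ is the \v{C}ech differential. Differential graded algebras are associative, but not necessarily graded commutative.

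In characteristic $p$, we denote by $C$ the Cartier operator on closed forms. It is multiplicative, commutes with pullbacks, fixes the forms $d\log f$, and identifies the de Rham cohomology of a smooth affine variety with its algebra of forms. For a closed $1$-form $\eta$ and a vector field $v$ one has
\begin{equation}\label{eq:cartier}
(C\eta)(v)^p=\eta(v^p)-v^{p-1}(\eta(v)),
\end{equation}
see \cite[\S7]{K1} and \cite[\S7.1]{K2}.

\section{Residues of singular subalgebroids}\label{sec:residues}

We recall the definition of residues, and then express their numerical values by a formula that makes sense over any field.

\subsection{Definition of the residue}

\begin{definition}
A {\bf foliated pair} $(M,Z,\cF)$ consists of a smooth quasi-projective variety $M$, a projective closed subset $Z\neq M$, and an involutive subbundle $\cF$ of the tangent bundle of $U:=M\setminus Z$. We write $n=\dim M$, $k=\operatorname{rk}\cF$ and $q=n-k$. We denote by $N\subset\Omega^1_U$ the annihilator of $\cF$.

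A {\bf foliated bundle} is a vector bundle $E$ on $M$ with a flat partial connection along $\cF$ on $E|_U$. It is {\bf of normal type} if $E|_U$ is $TU/\cF$ with the Bott connection.
\end{definition}

Let $\Bbbk=\CC$. A connection $\nabla$ of type $(1,0)$ on $E$ is {\bf adapted} if it extends the partial connection outside a compact set $\Sigma$. Outside $\Sigma$ its curvature lies in the ideal generated by $N$. Hence, for $\deg\varphi=l>q$, the Chern--Weil form $\varphi(\nabla)$ is supported in $\Sigma$. Choosing $\Sigma$ inside a neighbourhood $V$ which deformation retracts to $Z$, we obtain
$$\Res_\varphi(E,Z):=[\varphi(\nabla)]\in H^{2l}_c(V,\CC)\cong H_{2n-2l}(Z,\CC).$$
This class does not depend on $\nabla$. Its numerical values are the numbers $\int_M\varphi(\nabla)\wedge\xi$, where $\xi$ is a rational polynomial in Chern classes of algebraic vector bundles on $M$.

\begin{remark}\label{rem:reduce}
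It is enough to consider $\varphi$ a monomial in $s_1,\dots,s_r$, where $r=\operatorname{rk}E$, and $\xi$ a product of first Chern classes of line bundles. The first reduction is Newton's identities. For the second, let $f\colon M_1\to M$ be a tower of projective bundles splitting the bundles that occur in $\xi$. There is a product $\eta$ of first Chern classes with $f_*\eta=1$. Replace $(M,Z,\cF,E,\xi)$ by $(M_1,f^{-1}Z,f^{-1}\cF,f^*E,\eta\, f^*\xi)$. This preserves $q$, the numerical value, and the property of being of normal type.
\end{remark}

\subsection{Motivating examples}

\begin{ex}[{\bf Singular subalgebroids}]\label{ex:subalg}
Let $\cB\subset A$ be free of codimension $q$ off $Z$, and let $\cF$ be its image under the anchor over $U$. Any representation $E$ of $A$ is a foliated bundle. Conversely, every foliated bundle arises in this way. Indeed, take for $A$ the Atiyah algebroid of $E$, and for $\cB$ the sheaf of sections which over $U$ lie in the image of the partial connection.
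\end{ex}

\begin{ex}[{\bf Singular foliations}]\label{ex:fol}
Let $Z$ be a compact connected component of the singular set of an algebraic singular foliation $\cF$. Remove the other components from $M$. Resolving the Nash modification of $Q=TM/\cF$ gives a projective morphism $\pi\colon M'\to M$, with $M'$ smooth, which is an isomorphism over $U$ and for which $E:=\pi^*Q/\text{torsion}$ is locally free. Then $E$ is a foliated bundle of normal type on $(M',\pi^{-1}Z,\cF|_U)$.
\end{ex}

\begin{lemma}\label{lem:nash}
In Example \ref{ex:fol}, the class $\Res_\varphi(\cF,Z)-\pi_*\Res_\varphi(E,\pi^{-1}Z)$ is rational.
\end{lemma}

\begin{proof}
The residue of \cite{BB} is defined by a resolution $E_\bullet$ of $Q$ by real analytic vector bundles on $V$, with connections $\nabla_i$. Outside a compact set these are compatible with a $(1,0)$-connection on $Q$ extending the Bott connection. One substitutes the forms $s_j(\nabla_\bullet)=\sum(-1)^is_j(\nabla_i)$ into $\varphi$.

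Let $\nabla$ be an adapted connection on $E$ that agrees with this connection on $Q$ outside a compact set. The complex $\pi^*E_\bullet\to E$ is exact off $\pi^{-1}Z$, so it defines a class in the compactly supported $K$-theory of $\pi^{-1}V$. Up to sign, the compactly supported form $\beta_j=\pi^*s_j(\nabla_\bullet)-s_j(\nabla)$ represents $j!\,\mathrm{ch}_j$ of this class, and so it is rational in $H^*_c(\pi^{-1}V)$. Now $\pi^*\varphi(\nabla_\bullet)-\varphi(\nabla)$ is a rational polynomial in the $s_j(\nabla)$ and the $\beta_j$, and each of its terms contains some $\beta_j$. Hence it is rational in $H^*_c(\pi^{-1}V)$. Finally, $\pi$ has degree one.
\end{proof}

\begin{remark}\label{rem:product}
Suppose that $\varphi=\varphi_1\varphi_2$, with both factors rational of degree larger than $q$. The residue of $\varphi_i$ is a lift to $H^*_c(V,\CC)$ of a rational class on $V$, so that class also has a rational lift. A product of two compactly supported classes depends only on their images in $H^*(V)$. Hence $\Res_\varphi(E,Z)$ is rational. Every monomial in $s_1,\dots,s_q$ of degree larger than $3q$ factors in this way. We will not use this remark.
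\end{remark}

\subsection{Traces}\label{subsec:traces}

Let $\Bbbk$ be arbitrary, $M$ smooth and quasi-projective, and $Z\subset M$ projective. Let $W\subset M$ be a subvariety of dimension $m$, possibly singular. Its dualizing sheaf $\omega_W$ is a coherent sheaf of rational $m$-forms on $W$, and it contains the restrictions of the sections of $\Omega^m_M$. There is a trace
$$\int_W\colon H^m_Z(W,\omega_W)\to\Bbbk,$$
see \cite{L}. On classes coming from $H^m_Z(M,\Omega^m_M)$, it is the pairing with the fundamental class of $W$ in Hodge cohomology. We use the following standard properties.

\begin{itemize}
\item[(T1)] If $W\subset Z$, the trace of a product of $m$ first Chern classes is the image in $\Bbbk$ of the intersection number.
\item[(T2)] Let $\pi\colon M\to M_0$ be a projective morphism to a smooth variety, with $Z=\pi^{-1}Z_0$. If $W\to M_0$ is surjective and generically finite of degree $d$, then $\int_W\pi^*\eta=d\int_{M_0}\eta$ for $\eta\in H^m_{Z_0}(M_0,\Omega^m)$.
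\item[(T3)] Let $L$ be a line bundle on $M$, and $\sigma$ a nonzero rational section of $L|_W$. For $\eta\in H^{m-1}_Z(M,\Omega^{m-1})$,
$$\int_Wc_1(L)\,\eta=\sum_\Delta\ord_\Delta(\sigma)\int_\Delta\eta,$$
where $\Delta$ runs over the prime divisors of $W$.
\item[(T4)] In characteristic $p$, the Cartier operator on rational $m$-forms preserves $\omega_W$, and $(\int_WC\eta)^p=\int_W\eta$.
\end{itemize}

The first three express the compatibility of the Hodge cycle class with push-forward and intersection \cite{EZ,CR}. The last is the compatibility of traces with the finite Frobenius morphism, whose trace on top forms is $C$.

\subsection{An algebraic formula}\label{subsec:formula}

Let $(M,Z,\cF)$ be a foliated pair over $\Bbbk$.

\begin{definition}
A subvariety $W\not\subset Z$ is {\bf invariant} if the sections of $\cF$ preserve the ideal of $W\cap U$. We then put $q_W=\dim W-k$.
\end{definition}

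At the generic point of an invariant $W$, the bundle $\cF$ is a subspace of codimension $q_W$ of the tangent space. Therefore
\begin{equation}\label{eq:bott}
\text{a product of more than $q_W$ sections of $N$ vanishes at the generic point of $W$.}
\end{equation}

Choose a finite affine cover $\fU=(U_\alpha)$ of $M$ and a subfamily $\fU_0$ whose union is $U$. For a quasi-coherent sheaf, the \v{C}ech cochains on $\fU$ that vanish on $\fU_0$ compute cohomology with supports in $Z$.

For a foliated bundle $E$, choose algebraic connections $\nabla_\alpha$ on $E|_{U_\alpha}$, extending the partial connection whenever $U_\alpha$ belongs to $\fU_0$. Let $\theta_{\alpha\beta}=\nabla_\alpha-\nabla_\beta$ be the Atiyah cocycle. It takes values in $N\otimes\End E$ on $\fU_0$, and $\tr(\theta^j)$ represents $s_j(E)$ in Hodge cohomology.

Let $\varphi=s_{j_1}(E_1)\cdots s_{j_a}(E_a)$ be a monomial of degree $l$ in the classes of foliated bundles, and let $\varphi(\theta)$ be the corresponding product of cocycles. Let $W$ be invariant of dimension $m$, with $q_W<l\le m$. Let $\xi$ be a product of $m-l$ first Chern classes of arbitrary line bundles on $M$. By \eqref{eq:bott}, the $\omega_W$-valued cocycle $\varphi(\theta)\,\xi$ vanishes on $\fU_0$. We put
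$$\res_W(\varphi,\xi):=\int_W[\varphi(\theta)\,\xi]\in\Bbbk .$$
This does not depend on the covers and connections, because any two choices are restrictions of one choice on the disjoint union of the covers. If $l>q$, the cocycle $\varphi(\theta)$ vanishes on $\fU_0$ already in $M$. It then defines a class
$$\varphi_Z\in H^l_Z(M,\Omega^l),\qquad\text{and}\qquad\res_M(\varphi,\xi)=\int_M\varphi_Z\,\xi .$$

\begin{lemma}\label{lem:compare}
Let $\Bbbk=\CC$, and let $\varphi$ be a monomial of degree $l>q$ in the $s_j(E)$. Then $\langle\xi,\Res_\varphi(E,Z)\rangle=\pm\res_M(\varphi,\xi)$.
\end{lemma}

\begin{proof}
Choose a partition of unity $(\rho_\alpha)$ subordinate to $\fU$. As $Z$ is compact, we can arrange that the functions attached to members outside $\fU_0$ are supported in a small compact neighbourhood $\Sigma$ of $Z$. Then $\nabla=\sum\rho_\alpha\nabla_\alpha$ is adapted. Represent $\xi$ by a form of type $(n-l,n-l)$. The curvature of $\nabla$ has no $(0,2)$-part, so only its $(1,1)$-part $\Theta$ contributes to $\int_M\varphi(\nabla)\wedge\xi$.

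In the \v{C}ech--Dolbeault complex, the cochain $\tau_\alpha=\nabla-\nabla_\alpha$ satisfies $(\check\delta+\bar\partial)\tau=\theta+\Theta$. Replace the factors $\theta$ of $\varphi(\theta)$ by $-\Theta$, one at a time. Each step adds the differential of a cochain with $l$ factors chosen among $\theta,\tau,\Theta$. On the members of $\fU_0$, and outside $\Sigma$, the $(1,0)$-parts of these factors lie in $N$, so the cochain vanishes there. Hence $\varphi(\theta)$ and $\varphi(-\Theta)$ define the same class with supports in $\Sigma$. The lemma follows, since the algebraic trace is $\pm(2\pi i)^{-n}$ times integration.
\end{proof}

\section{Invariant subvarieties in positive characteristic}\label{sec:invariant}

In this section $(M,Z,\cF)$ is a foliated pair over a field $\Bbbk$ of characteristic $p$. We construct the invariant subvarieties on which residues will be computed.

\subsection{Invariant flags}\label{subsec:flags}

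Let $F$ be a finitely generated extension of $\Bbbk$. We use the descent theorem of Jacobson and Cartier (\cite[\S IV.8]{J}, \cite[Thm.~5.1]{K1}) in the following form. Let $\mathcal G\subset\Der(F)$ be an $F$-subspace closed under brackets and $p$-th powers. Then an $F$-vector space with a flat $\mathcal G$-connection that respects $p$-th powers is spanned by its parallel vectors.

An involutive subspace $\cF_F\subset\Der(F)$ has a commuting basis $v_1,\dots,v_k$, namely a basis dual to the differentials of $k$ suitable functions. Let $\overline{\cF}$ be the $F$-span of the commuting derivations $v_i^{p^e}$, $e\geq0$. By the formulas of Jacobson and Hochschild, it is closed under brackets and $p$-th powers.

\begin{lemma}\label{lem:triangular}
Let $E_F$ be an $F$-vector space of dimension $r<p$ with a flat $\cF_F$-connection $\nabla$. After a finite separable extension of $F$ of degree prime to $p$, it has a complete flag stable under $\nabla$.
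\end{lemma}

\begin{proof}
Derivations extend uniquely to finite separable extensions. By induction on $r$, it is enough to find a proper nonzero stable subspace when $r>1$.

\claim{$E_F$ has a parallel endomorphism which is not a scalar.}

The operators $\nabla_{v_i}^{p^e}$ commute, and each satisfies the Leibniz rule with respect to its symbol $v_i^{p^e}$. Their $F$-span $\mathfrak g$ is closed under brackets and $p$-th powers. Choose $D_1,\dots,D_s$ among these operators so that their symbols form a basis of $\overline{\cF}$. Each of the operators can be written $\sum f_aD_a+h$, with $f_a\in F$ and $h\in\End E_F$. Since it commutes with $\nabla_{v_i}$, taking symbols gives $v_i(f_a)=0$, and then $[\nabla_{v_i},h]=0$. So all these endomorphisms $h$ are parallel. They span the kernel of the symbol map $\mathfrak g\to\overline{\cF}$.

If one of them is not a scalar, we are done. Otherwise the action of $\mathfrak g$ on $\End E_F$ by commutators factors through $\overline{\cF}$, and it respects $p$-th powers. By descent, $\End E_F$ is then spanned by parallel endomorphisms, and one of these is not a scalar.\claimend

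Let $h$ be as in the claim. Since $r<p$, its distinct eigenvalues $\lambda_j$ are separable over $F$, of degree less than $p$, and their multiplicities $m_j$ are nonzero modulo $p$. Any $v\in\cF_F$ kills the coefficients of the characteristic polynomial $\prod(T-\lambda_j)^{m_j}$. Hence $\sum m_jv(\lambda_j)/(T-\lambda_j)=0$, so $v(\lambda_j)=0$ for all $j$. The kernel of $h-\lambda_1$ is the required subspace over $F(\lambda_1)$.
\end{proof}

Let $E$ be a foliated bundle of rank $r$, and $\pi\colon P\to M$ its bundle of complete flags. The partial connection lifts $\cF$ to an involutive subbundle $\widetilde\cF$ over $\pi^{-1}U$, again of rank $k$. Thus $(P,\pi^{-1}Z,\widetilde\cF)$ is a foliated pair. The partial connection of $\pi^*E$ along $\widetilde\cF$ preserves the tautological flag. So the graded pieces $L_1,\dots,L_r$ of this flag are foliated line bundles.

\begin{prop}\label{prop:flag}
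Suppose $r<p$.
\begin{itemize}
\item[a)] There is an invariant subvariety $W\subset P$ of dimension $n$ which maps onto $M$ with degree prime to $p$.
\item[b)] If $E$ is of normal type, $W$ can be chosen birational to $M$, and such that each $L_i|_W$ has a nonzero parallel rational section.
\end{itemize}
\end{prop}

\begin{proof}
a) Apply Lemma \ref{lem:triangular} with $F=\Bbbk(M)$. A flag over an extension $F'$ is an $F'$-point of $P$. Let $W$ be the closure of its image, so that $F\subset\Bbbk(W)\subset F'$. Stability of the flag means that $\widetilde\cF$ is tangent to $W$ at its generic point. Since the ideal of $W$ is prime, $W$ is invariant.

b) Here $E_F=\Der(F)/\cF_F$. The subspace $\overline{\cF}/\cF_F$ is spanned by the classes of the $v_i^{p^e}$, which are parallel. The quotient $\Der(F)/\overline{\cF}$ is spanned by parallel vectors too, by descent, because $\operatorname{ad}(v)^p=\operatorname{ad}(v^p)$. So $E_F$ has a stable flag over $F$ whose graded pieces are spanned by parallel vectors. Take the corresponding $W$.
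\end{proof}

\subsection{Invariant divisors}\label{subsec:divisors}

\begin{lemma}\label{lem:divisor}
Let $W$ be an invariant subvariety of a foliated pair, $L$ a foliated line bundle, and $\sigma$ a nonzero parallel rational section of $L|_W$. Let $\Delta\not\subset Z$ be a prime divisor of $W$ which is not invariant. Then $p$ divides $\ord_\Delta(\sigma)$.
\end{lemma}

\begin{proof}
Let $R=\cO_{W,\Delta}$. As $\Delta$ is not invariant, there are a local section $v$ of $\cF$ and an element $x$ of the maximal ideal of $R$ with $v(x)=1$. Write $\sigma=fe$, where $e$ is a local generator of $L$. Since $\sigma$ is parallel, $v(f)\in fR$. So $v$ preserves both $R$ and $fR$, and it acts on the two modules in the formula
$$\ord_\Delta(\sigma)=\operatorname{length}\frac{R}{R\cap fR}-\operatorname{length}\frac{fR}{R\cap fR}.$$

Let $S$ be either of these modules, and put $S_i=x^iS/x^{i+1}S$. Multiplication by $x$ is an $R$-linear surjection $S_{i-1}\to S_i$. The operator $v$ induces a map $S_i\to S_{i-1}$, and the composition is multiplication by $i$. Hence $S_{i-1}\cong S_i$ whenever $p\nmid i$. So the modules $S_i$ come in blocks of $p$ isomorphic ones, and $p$ divides the length of $S$.
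\end{proof}

\section{Residues and the Cartier operator}\label{sec:cartier}

We keep a foliated pair $(M,Z,\cF)$ in characteristic $p$, and show that residues of high degree lie in $\FF_p$. In \S\ref{subsec:models} and \S\ref{subsec:lines} we also fix an invariant subvariety $W$ of dimension $m=k+q_W$.

\subsection{Models of the de Rham complex}\label{subsec:models}

Call an affine open set $V\subset U$ {\bf small} if it has \'etale coordinates $x_1,\dots,x_n$ such that $dx_1,\dots,dx_k$ restrict to a frame of $\cF^*$. Small open sets cover $U$ and are closed under finite intersections.

\begin{definition}
A {\bf model} $(\cA,\cI,\cA_W)$ consists of two presheaves $\cA,\cA_W$ of non-negatively graded differential algebras on the small open sets, a differential ideal $\cI\subset\cA$, and a morphism $\cA\to\cA_W$ which kills $\cI^{q_W+1}$. A morphism of models is a {\bf quasi-isomorphism} if it is one on each of the three complexes, over each small open set.
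\end{definition}

\begin{ex}
Let $\Omega$ be the de Rham algebra of $U$, and $\Omega_W$ its quotient by the forms that restrict to zero at the generic point of $W$. By \eqref{eq:bott}, $(\Omega,\,N\wedge\Omega,\,\Omega_W)$ is a model. Notice that $\Omega^i_W=0$ for $i>m$.
\end{ex}

The next proposition is proved in Appendix \ref{app:model}. In it, we transport $C$ to the cohomology of the other two models by means of the quasi-isomorphisms.

\begin{prop}\label{prop:model}
There are quasi-isomorphisms of models $\Omega\to\cC\leftarrow\cC^b$, and presheaves of subcomplexes $K_0\subset K_1\subset\dots\subset\cC^b_W$, such that:
\begin{itemize}
\item[a)] $K_iK_j\subset K_{i+j}$;
\item[b)] $K_0$ contains all elements of degree $0$, and $K_1$ contains all elements of degree $1$;
\item[c)] if $\eta\in\cC^b$ is a cocycle of degree $1$ with $C[\eta]\in N$, then its image in $\cC^b_W$ lies in $K_0$;
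\item[d)] $H^i(K_{k-1}(V))=0$ for all $i\geq m$ and all small $V$.
\end{itemize}
\end{prop}

\subsection{Products of first Chern classes}\label{subsec:lines}

\begin{thm}\label{thm:lines}
Let $L_1,\dots,L_m$ be line bundles on $M$, of which the first $l$ are foliated. If $l\geq2q_W+2$, then
$$\res_W\big(c_1(L_1)\cdots c_1(L_l),\;c_1(L_{l+1})\cdots c_1(L_m)\big)\in\FF_p .$$
\end{thm}

\begin{proof}
Choose the covers so that the members of $\fU_0$ are small, and trivialize the $L_i$ on the members of $\fU$. Let $\gamma_i$ be the cocycle $d\log$ of the transition functions of $L_i$. For $i\le l$, let $a_i$ be the $0$-cochain of connection forms, so that the Atiyah cocycle is $\theta_i=\gamma_i-\check\delta a_i$. Put
$$t=\sum_{i=1}^l\theta_1\cdots\theta_{i-1}\,a_i\,\gamma_{i+1}\cdots\gamma_m ,$$
regarded as an $(m-1)$-cochain with values in $\omega_W$. The residue is the trace of
$$\theta_1\cdots\theta_l\,\gamma_{l+1}\cdots\gamma_m=\gamma_1\cdots\gamma_m-\check\delta t .$$
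The Cartier operator fixes $\gamma_1\cdots\gamma_m$, so it changes this cocycle by $\check\delta(t-Ct)$. We will prove that
\begin{equation}\label{eq:goal}
[Ct-t]=0\quad\text{in }\check H^{m-1}(\fU_0,\omega_W).
\end{equation}
Granting this, $\check\delta(t-Ct)$ is the coboundary of a cochain that vanishes on $\fU_0$. Thus our class in $H^m_Z(W,\omega_W)$ is fixed by $C$, and its trace lies in $\FF_p$ by (T4).

From now on all cochains are on $\fU_0$. For a presheaf of complexes $\cA$, we write $(\check\cA,D)$ for its total \v{C}ech complex. Let $(\cA,\cI,\cA_W)$ be any of the three models of Prop.~\ref{prop:model}. We attach to it three complexes.
\begin{itemize}
\item $\cT\subset\cA$ consists of $\cA^0$ and the cocycles of degree $1$.
\item $\cN\subset\cT$ consists of $\cA^0$ and the cocycles $\eta$ of degree $1$ with $C[\eta]\in N$.
\item $\cA'_W$ is the quotient of $\cA_W$ by the elements of degree less than $m$, and by the cocycles of degree $m$ whose class is killed by $C\colon H^m(\cA_W)\cong H^m(\Omega_W)\to\omega_W$.
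\end{itemize}
The only cohomology of $\cA'_W$ is in degree $m$, and $C$ embeds it in $\omega_W$. This gives a map
\begin{equation}\label{eq:edge}
H^{2m-1}(\check\cA'_W)\to\check H^{m-1}(\fU_0,\omega_W).
\end{equation}

Consider the algebra of normalized cochains on the $1$-simplex with values in $\check\cA$. This is the familiar product on mapping cones used in Deligne cohomology. Its elements are triples $(R,R',u)$ with $|R|=|R'|=|u|+1$, and
\begin{align*}
D(R,R',u)&=(DR,\;DR',\;R'-R-Du),\\
(R_1,R_1',u_1)(R_2,R_2',u_2)&=(R_1R_2,\;R_1'R_2',\;u_1R_2'+(-1)^{|R_1|}R_1u_2).
\end{align*}
Let $G$ be the subcomplex of triples with $R\in\check\cI$ and $R'\in\check\cN$. Identify $X\in\check\cT$ with the triple $(X,X,0)$.

Take a product of $l$ elements of $G$ and $m-l$ elements of $\check\cT$. Its first component vanishes in $\check\cA_W$, because $l>q_W$. Its second component vanishes in $\check\cA'_W$. Indeed, a product of $l$ homogeneous sections of $\cN$ and $m-l$ of $\cT$ either has degree less than $m$, or is a product of cocycles whose image under $C$ vanishes on $W$ by \eqref{eq:bott}. So, up to sign, taking the third component is a chain map to $\check\cA'_W$. Together with \eqref{eq:edge} it gives a map
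$$y\colon H^2(G)^{l}\times H^2(\check\cT)^{m-l}\to\check H^{m-1}(\fU_0,\omega_W).$$
On cocycles $(R_i,R_i',u_i)$ and $X_j$, the value of $y$ is the class of
\begin{equation}\label{eq:Y}
Y=\sum_{i=1}^lR_1\cdots R_{i-1}\,u_i\,R'_{i+1}\cdots R'_l\,X_{l+1}\cdots X_m .
\end{equation}
The quasi-isomorphisms of Prop.~\ref{prop:model} induce quasi-isomorphisms on $\cT$, $\cN$, $G$ and $\cA'_W$. Hence $y$ is the same map for the three models, and \eqref{eq:goal} follows from the two claims below.

\claim{For the model $\Omega$, the class $[Ct-t]$ is a value of $y$.}

For $i\le l$, choose a $0$-cochain $a_i'$ of closed $1$-forms with $Ca_i'=a_i$. Put
$$R_i=\gamma_i-Da_i,\qquad R_i'=\gamma_i-Da_i',\qquad u_i=a_i-a_i',$$
and put $X_j=\gamma_j$ for $j>l$. We have $R_i=\theta_i-da_i\in\check\cI$, because the partial connection is flat. We have $R'_i\in\check\cN$, because $CR_i'=\theta_i$. So $(R_i,R_i',u_i)$ is a cocycle of $G$. Let
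$$T=\sum_{i=1}^lR_1\cdots R_{i-1}\,a_i\,\gamma_{i+1}\cdots\gamma_m,\qquad
T'=\sum_{i=1}^lR'_1\cdots R'_{i-1}\,a'_i\,\gamma_{i+1}\cdots\gamma_m .$$

Then $Y+T'-T$ is a coboundary. To see this, consider cochains on the $2$-simplex. For $i\le l$, assign $R_i,R_i',\gamma_i$ to the vertices $0,1,2$, assign $u_i,a_i',a_i$ to the edges $01,12,02$, and assign $0$ to the face. These are cocycles. So is their product with the constant cochains $\gamma_j$, $j>l$, and this product takes the values $Y,T',T$ on the three edges.

On $W$ the terms of $T$ containing some $da_i$ vanish, since their form degree exceeds $m$. So $T$ restricts to $t$. Moreover $CT'=t$, as $C$ is multiplicative. Hence \eqref{eq:edge} sends $[Y]$ to $[Ct-t]$.\claimend

\claim{For the model $\cC^b$, the map $y$ is zero.}

Take arbitrary cocycles $(R_i,R_i',u_i)$ and $X_j$ of degree $2$, and consider their images in $\check\cC^b_W$. By b) and c) of Prop.~\ref{prop:model},
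$$R_i'\in\check K_0,\qquad u_i\in\check K_1,\qquad X_j\in\check K_1 .$$
Since $K_1$ is a subcomplex, $R_i=R'_i-Du_i$ lies in $\check K_1$ too. The terms of \eqref{eq:Y} with more than $q_W$ factors $R_i$ vanish on $W$. By a), the remaining terms lie in $\check K_j$ for
$$j=q_W+1+(m-l)\le m-q_W-1=k-1 .$$
This inequality is where the bound $l\geq 2q_W+2$ is needed.

Let $K'$ be the quotient of $K_{k-1}$ by its elements of degree less than $m$ and its cocycles of degree $m$. By d), these cocycles are coboundaries, so $K'$ maps to $(\cC^b_W)'$. Again by d), $K'$ is acyclic over each small open set. The values of $DY=R_1'\cdots R_l'X_{l+1}\cdots X_m$ lie in $K_{k-1}$, and they either have degree less than $m$ or are cocycles of degree $m$. So $Y$ is a cocycle of the acyclic complex $\check K'$, and its class vanishes.
\end{proof}

\subsection{Bundles of arbitrary rank}

\begin{thm}\label{thm:charp}
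Let $E$ be a foliated bundle of rank $r<p$. Let $\varphi$ be a monomial of degree $l$ in $s_1(E),\dots,s_r(E)$, and $\xi$ a product of $n-l$ first Chern classes of line bundles. Then $\res_M(\varphi,\xi)\in\FF_p$ in each of the following cases:
\begin{itemize}
\item[a)] $l\geq2q+2$;
\item[b)] $E$ is of normal type and $l=2q+1$.
\end{itemize}
\end{thm}

\begin{proof}
We use the flag bundle $\pi\colon P\to M$ of \S\ref{subsec:flags}, and write $\xi$ also for $\pi^*\xi$.

\claim{Let $W\subset P$ be invariant with $q_W\le q$. Let $\psi$ be a monomial in the $s_j(E)$ of degree larger than $q$, and $\mu$ a monomial in the $c_1(L_i)$, such that $\mu\,\psi\,\xi$ has degree $\dim W$. If $\deg\mu+\deg\psi\geq2q_W+2$, then $\int_W\mu\,\pi^*\psi_Z\,\xi\in\FF_p$.}

The integral is $\res_W(\mu\,\psi(\pi^*E),\xi)$, computed with connections on $\pi^*E$ pulled back from $M$. We may instead use local connections that preserve the tautological flag. Then $\theta$ is triangular, and $\tr(\theta^j)=\sum_i\theta_i^j$, where $\theta_i$ is the Atiyah cocycle of $L_i$. So the integral is a sum of residues to which Theorem \ref{thm:lines} applies.\claimend

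a) Take $W$ as in Prop.~\ref{prop:flag} a), of degree $d$ over $M$. Then $q_W=q$. By (T2) and the claim,
$$d\cdot\res_M(\varphi,\xi)=\int_W\pi^*\varphi_Z\,\xi\in\FF_p,$$
and $d$ is invertible modulo $p$.

b) Now $r=q$, so $\varphi=s_j\psi$ with $1\le j\le q$. Hence $\deg\psi>q$, and $\varphi_Z=s_j(E)\,\psi_Z$. Take $W$ as in Prop.~\ref{prop:flag} b), with parallel rational sections $\sigma_i$ of $L_i|_W$. By (T2) and (T3),
$$\res_M(\varphi,\xi)=\sum_i\int_Wc_1(L_i)^j\,\pi^*\psi_Z\,\xi
=\sum_i\sum_\Delta\ord_\Delta(\sigma_i)\int_\Delta c_1(L_i)^{j-1}\,\pi^*\psi_Z\,\xi .$$
There are three kinds of prime divisors $\Delta\subset W$.
\begin{itemize}
\item If $\Delta\subset\pi^{-1}Z$, the integral lies in $\FF_p$ by (T1).
\item If $\Delta\not\subset\pi^{-1}Z$ is not invariant, its coefficient vanishes in $\Bbbk$ by Lemma \ref{lem:divisor}.
\item If $\Delta$ is invariant, then $q_\Delta=q-1$ and $j-1+\deg\psi=2q=2q_\Delta+2$. So the integral lies in $\FF_p$ by the claim.\qedhere
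\end{itemize}
\end{proof}

\section{Rationality over the complex numbers}\label{sec:complex}

We deduce the main results from Theorem \ref{thm:charp}, and then check that their bounds cannot be lowered.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thmx:A} and \ref{thmx:B}]
By Example \ref{ex:subalg}, Lemma \ref{lem:nash}, Remark \ref{rem:reduce} and Lemma \ref{lem:compare}, it is enough to study the number
$$\varrho=\res_M(\varphi,\xi)\in\CC$$
for a foliated bundle $E$ of rank $r$, with $\varphi$ and $\xi$ of the form considered in Theorem \ref{thm:charp}. For Theorem \ref{thmx:A}, the bundle $E$ is of normal type.

Choose a smooth projective compactification $\overline M$ of $M$. The set $Z$ is closed in $\overline M$. All our data are defined over a finitely generated subring $R\subset\CC$ containing $1/r!$. These data are $\overline M$, $M$, $Z$, $\cF$, the bundles, the covers, the local connections and, for normal type, the isomorphism $E|_U\cong TU/\cF$. After enlarging $R$, we may assume that $\overline M_R$ is smooth and projective with geometrically connected fibres, and that the data have their defining properties over $R$.

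The cocycle $\varphi(\theta)\,\xi$ then defines a class in $H^n_Z(M_R,\Omega^n)=H^n_Z(\overline M_R,\Omega^n)$. The trace $H^n(\overline M_R,\Omega^n)\to R$ commutes with base change \cite[\S3.6]{Co}. So $\varrho\in R$, and the image of $\varrho$ under any homomorphism to an algebraically closed field is the residue of the corresponding fibre.

\claim{If $l>q+1$, then $\varrho$ is algebraic.}

This is the rigidity argument of \cite{BB}. We may assume that $S=\operatorname{Spec}(R\otimes_\ZZ\CC)$ is smooth. Restrict the family to a holomorphic disc in $S$. On the total space the foliation has codimension $q+1<l$. Choose a connection on $E$ which is adapted outside a neighbourhood of the family of sets $Z$, this neighbourhood being proper over the disc. Then $\varphi(\nabla)\wedge\xi$ is a closed form whose support is proper over the disc. By Stokes' theorem its integrals over the fibres are all equal. So $\varrho$ is locally constant on $S$. It therefore has finitely many images under the homomorphisms $R\to\CC$, and hence is algebraic.\claimend

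Now assume that $l\geq2q+2$, or that $E$ is of normal type with $l=2q+1$ and $q\geq1$. In both cases $\varrho$ is algebraic by the claim. By Theorem \ref{thm:charp}, every homomorphism $R\to\overline\FF_p$ sends $\varrho$ into $\FF_p$. By Chevalley's theorem, for almost all $p$ every homomorphism $\ZZ[\varrho]\to\overline\FF_p$ extends to $R$. So the minimal polynomial of $\varrho$ splits into linear factors modulo almost every prime. By Kronecker's theorem, a special case of Chebotarev's, it has degree one.
\end{proof}

\subsection{Examples}\label{subsec:examples}

The examples that show optimality come from a wide Lie subalgebroid whose isotropy has irrational slope in a torus.

Fix $s,e\geq0$, and put $g=2s+e$ and $\alpha=\sqrt2$. Let $X=(\CC/\ZZ[i])^g$. Let $H_1$ be the block diagonal matrix with $s$ blocks $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and a zero block of size $e$. Let $H_2$ be the identity matrix. The Appell--Humbert theorem provides line bundles $L_1,L_2$ on $X$ whose factors of automorphy, for a lattice vector $\lambda$, are constant multiples of $\exp(\pi\,{}^tzH_j\bar\lambda)$. Their Chern classes $x_1,x_2$ satisfy
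\begin{equation}\label{eq:intersection}
\frac1{g!}\int_X(t_1x_1+t_2x_2)^g=\det(t_1H_1+t_2H_2)=t_2^e\,(t_2^2-2t_1^2)^s .
\end{equation}

On the universal cover, let $y_1,y_2$ be the fibre coordinates, and put $v=\alpha y_1\partial_{y_1}+y_2\partial_{y_2}$. Let $w$ be a constant vector field on $\CC^g$ with $H_1w=\alpha w$. The deck transformation attached to $\lambda$ fixes $v$ and sends $w$ to $w+\pi({}^tw\bar\lambda)\,v$. So $v$ and the fields $w$ span a wide Lie subalgebroid $B$ of the Atiyah algebroid of the $(\CC^*)^2$-bundle of $(L_1,L_2)$. It has rank $s+1$ and trivial determinant, and it is algebraic since $X$ is projective.

By \eqref{eq:intersection} and Taylor's formula, for a rational function $f$ regular at $(\alpha,1)$ we have
$$I(f):=\int_Xf(\alpha+x_1,1+x_2)=\big(\partial_2^e(\partial_2^2-2\partial_1^2)^sf\big)(\alpha,1).$$
Put
$$b_e=\sum_{j=0}^s\binom sj\frac{(-1)^j}{e+1+2j}=\frac{2^ss!}{(e+1)(e+3)\cdots(e+2s+1)} .$$
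Expanding the operator by the binomial theorem gives
\begin{equation}\label{eq:I}
I\Big(\frac{t_1^{g+1}}{t_2}\Big)=(-1)^{g+s}(g+1)!\,\alpha^{g+1}\,b_e,\qquad
I\Big(\frac{t_2^{g+1}}{t_1}\Big)=(g+1)!\,\alpha^{-1}\,b_0 .
\end{equation}

\begin{ex}[{\bf The bound in Theorem \ref{thmx:A}}]\label{ex:sharpA}
Given $k\geq1$ and $n\geq2k$, take $s=k-1$ and $e=n-2k$, so that $g=n-2$. The algebroid $B$ acts on the projective $n$-fold $\PP(L_1\oplus L_2\oplus\cO)$. It induces a foliation $\cF$ with $k$-dimensional leaves, singular exactly along the three coordinate sections. Let $Z\cong X$ be the zero section of $L_1\oplus L_2$.

Along $Z$, the determinant of the normal sheaf is $L_1\otimes L_2$, with $v$ acting by the weight $\alpha+1$. A connection adapted to $\cF$ is in particular adapted to the vector field $v$, which vanishes nondegenerately along $Z$. So Bott's residue formula \cite{Bo} gives
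$$\Res_{c_1^n}(\cF,Z)=\pm I\Big(\frac{(t_1+t_2)^n}{t_1t_2}\Big).$$
The functional $I$ takes integer values on integer forms of degree $g$. Hence, up to sign and modulo $\ZZ$, the residue is the sum of the two numbers in \eqref{eq:I}.

If $g$ is odd, the first of them is rational and the second is not. If $g$ is even, their sum is
$$(g+1)!\,\alpha^{-1}\big(b_0+(-1)^s2^{g/2+1}b_e\big).$$
The bracket is nonzero, because $b_0/b_e$ is a quotient of odd integers. So the residue is irrational in both cases. In particular the conjecture of Baum and Bott does need a restriction on the degree.
\end{ex}

\begin{ex}[{\bf The bound in Theorem \ref{thmx:B}}]\label{ex:sharpB}
Take $s=q$ and $e=0$. Let $M$ be the total space of $L_2$, of dimension $n=2q+1$, with zero section $Z$. The action algebroid of $B$ on $M$ is free of codimension $q$ off $Z$. The pullback $E$ of $L_1$ is a representation of it. By Bott's formula, $\Res_{c_1^n}(E,Z)=\pm I(t_1^{g+1}/t_2)$. This is irrational by \eqref{eq:I}, since $g=2q$ is even.
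\end{ex}

Example \ref{ex:sharpA} completes the proof of the Corollary in the Introduction. For degrees $l<n$, take an example of dimension $l$, pull it back to its product with $\PP^{n-l}$, and pair the residue with the $(n-l)$-th power of the hyperplane class. This gives irrational numerical values for foliations in all degrees $q<l\le2q$, and for singular subalgebroids in all degrees $q<l\le2q+1$.

\appendix
\section{A technical proposition about the de Rham complex}\label{app:model}

We prove Prop.~\ref{prop:model}. On $\Omega$, the operator $\iota_{v^p}-L_v^{p-1}\iota_v$ suggested by \eqref{eq:cartier} is a chain map, but it is not a derivation. We construct a model on which it becomes one for $v\in\cF$. The complex $\cC$ is the \v{C}ech--Alexander double complex of crystalline cohomology \cite{BO}, and $\cC^b$ is its subcomplex of basic elements.

We work with sections over a small open set $V$, with coordinates $x_1,\dots,x_n$. Let $v_1,\dots,v_k$ be the frame of $\cF$ dual to $dx_1,\dots,dx_k$. These fields commute, because their brackets lie in $\cF$ and kill $x_1,\dots,x_k$. Brackets of operators are graded commutators.

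\subsection*{The model \texorpdfstring{$\cC$}{C}}

Let $\cD$ be the divided power envelope of the diagonal in $V\times V$. We regard it as an $\cO$-algebra through the second projection. Differentiation in the second factor is a flat connection $\nabla$ on $\cD$, acting by derivations. With $z_i=1\otimes x_i-x_i\otimes1$, the monomials $z^{[I]}$ form an $\cO$-basis of $\cD$, and $\nabla_vz_i^{[j]}=v(x_i)\,z_i^{[j-1]}$.

Let $(\cE,\delta)$ be the universal associative differential graded $\cO$-algebra generated by $\cD$ in degree $0$, with $\cO$ central and $\delta\cO=0$. We complete it in each degree for the divided power filtration. The elements of $\cE^a$ are then the formal $\cO$-linear combinations of the monomials
$$z^{[I_0]}\,\delta z^{[I_1]}\cdots\delta z^{[I_a]},\qquad I_1,\dots,I_a\neq0 .$$
The differential $\delta$ maps the monomials with $I_0\neq0$ bijectively onto those with $I_0=0$ and $a\geq1$. So $\cO\to\cE$ is an $\cO$-linear homotopy equivalence.

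The connection extends to $\cE$ by derivations commuting with $\delta$. Let $d$ be its de Rham differential. With the differential $\delta+d$, the triple
$$\cC=\cE\otimes_\cO\Omega,\qquad\cE\otimes_\cO(N\wedge\Omega),\qquad\cC_W=\cE\otimes_\cO\Omega_W$$
is a model. Filtering by form degree shows that $\Omega\to\cC$ is a quasi-isomorphism of models.

\subsection*{The model \texorpdfstring{$\cC^b$}{Cb}}

For $v\in\cF$, the contraction $\iota_v$ and the Lie derivative $L_v=[d,\iota_v]$ act on these three complexes, and both have zero bracket with $\delta$. Call an element {\bf basic} if it is killed by all these operators. It is enough to test $v_1,\dots,v_k$. The basic elements form a model $\cC^b$.

\begin{lemma}
The inclusion $\cC^b\to\cC$ is a quasi-isomorphism of models.
\end{lemma}

\begin{proof}
Fix one of the three complexes and fix the degree in $\cE$. It is enough to prove the statement for the differential $d$. Put $v=v_1$ and $z=z_1$, so that $L_vz^{[j]}=z^{[j-1]}$ and $\iota_vdz=1$. By completeness, the operator
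$$\Pi=\sum_{j\geq0}(-z)^{[j]}L_v^j$$
is well defined. It is a projection onto $\ker L_v$, it kills $z^{[j]}\ker L_v$ for $j>0$, and every element satisfies $\eta=\sum_jz^{[j]}\,\Pi L_v^j\eta$. It follows that every element is uniquely of the form
$$\sum_{j\geq0}z^{[j]}(\eta_j+dz\cdot\eta_j'),$$
with $\eta_j$ and $\eta'_j$ killed by $L_v$ and $\iota_v$. Since $dz^{[j]}=z^{[j-1]}dz$, the subcomplex killed by $L_v$ and $\iota_v$ is a deformation retract. On this subcomplex we repeat the argument with $(v_2,z_2)$, and so on. This is possible because the $v_i$ commute and $v_i(x_j)=\delta_{ij}$ for $i,j\le k$.
\end{proof}

\subsection*{The derivations}

Let $\psi_v=\nabla_v^p-\nabla_{v^p}$ be the $p$-curvature of $\cD$. It is an $\cO$-linear derivation which commutes with $\nabla$, and $\psi_{fv+v'}=f^p\psi_v+\psi_{v'}$ \cite[\S5]{K1}. Let $h_v$ be the continuous derivation of degree $-1$ of $\cC$ defined by
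$$h_v(\cD)=0,\qquad h_v(\Omega)=0,\qquad h_v(\delta f)=\psi_vf\quad(f\in\cD).$$
Evaluating on the generators $f$, $\delta f$ and $dx_i$ gives
\begin{equation}\label{eq:cartan}
[d,h_v]=0,\qquad[\delta,h_v]=L_v^p-L_{v^p}.
\end{equation}

For $v\in\cF$ put
$$\kappa_v=h_v+\iota_{v^p}.$$
This is a derivation of degree $-1$. It also acts on $\cC_W$, because $v^p$ preserves the ideal of $W$. By \eqref{eq:cartan},
\begin{equation}\label{eq:kappa}
[\delta+d,\kappa_v]=L_v^p .
\end{equation}

\begin{lemma}\label{lem:kappa}
Let $v,v'\in\cF$.
\begin{itemize}
\item[i)] The derivations $\kappa_v$ anticommute with each other and square to zero.
\item[ii)] They preserve the basic elements. On these they anticommute with $\delta+d$, and $\kappa_{fv+v'}=f^p\kappa_v+\kappa_{v'}$.
\item[iii)] For a cocycle $\eta\in\cC^b$ of degree $1$, we have $\kappa_v\eta=(C[\eta])(v)^p$.
\end{itemize}
\end{lemma}

\begin{proof}
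i) The algebra $\cC$ is topologically generated in degrees $0$ and $1$. So every continuous derivation of degree $-2$ vanishes.

ii) For the same reason $[\iota_{v'},\kappa_v]=0$ and $[\iota_{v'},h_v]=0$. Together with \eqref{eq:cartan}, this gives $[L_{v'},\kappa_v]=\iota_{[v',v^p]}$. The field $[v',v^p]=-\operatorname{ad}(v)^p(v')$ lies in $\cF$. Hence $\kappa_v$ preserves basic elements. On these, the right-hand side of \eqref{eq:kappa} vanishes. The last formula holds because $(fv+v')^p\equiv f^pv^p+v'^p$ modulo $\cF$.

iii) By \eqref{eq:kappa}, the operator $\kappa_v-L_v^{p-1}\iota_v$ anticommutes with $\delta+d$ on the whole of $\cC$. It kills the elements of degree $0$, so its value on a cocycle of degree $1$ depends only on the cohomology class. On basic elements it equals $\kappa_v$. On a closed $1$-form of $\Omega$, its value is the right-hand side of \eqref{eq:cartier}.
\end{proof}

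\begin{proof}[Proof of Prop.~\ref{prop:model}]
Let $K_j(V)$ consist of the elements of $\cC^b_W(V)$ killed by all products of $j+1$ operators $\kappa_v$. By Lemma \ref{lem:kappa} ii), this is a subcomplex, and it is enough to test the operators $\kappa_i:=\kappa_{v_i}$. In particular $K_j$ is compatible with restrictions. Property a) is the Leibniz rule, b) holds for degree reasons, and c) follows from Lemma \ref{lem:kappa} iii).

For d), choose cocycles $\epsilon_1,\dots,\epsilon_k\in\cC^b(V)$ of degree $1$ with $C[\epsilon_j]=dx_j$. By Lemma \ref{lem:kappa} iii) we have $\kappa_i\epsilon_j=\delta_{ij}$, and so
$$\kappa_i(\epsilon_j\eta)+\epsilon_j\kappa_i\eta=\delta_{ij}\,\eta\qquad\text{for all }\eta\in\cC^b_W(V).$$
Taking $i=j=1$ gives $\cC^b_W(V)=\ker\kappa_1\oplus\epsilon_1\ker\kappa_1$. The subcomplex $\ker\kappa_1$ is stable under $\kappa_j$ and under multiplication by $\epsilon_j$ for $j>1$, so we can iterate. Write $\epsilon_J$ for the increasing product over $J\subset\{1,\dots,k\}$. We obtain decompositions of complexes
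$$\cC^b_W(V)=\bigoplus_J\epsilon_JK_0(V),\qquad K_j(V)=\bigoplus_{|J|\le j}\epsilon_JK_0(V),$$
in which $\epsilon_JK_0(V)$ is a copy of $K_0(V)$ shifted up by $|J|$.

The complex $\cC^b_W(V)$ is quasi-isomorphic to $\Omega_W(V)$, so it has no cohomology in degrees above $m$. The summand with $|J|=k$ then shows that $K_0(V)$ has none above $m-k$. Hence $K_{k-1}(V)$ has none above $m-1$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} I.~Androulidakis and G.~Skandalis. The holonomy groupoid of a singular foliation. \emph{J. Reine Angew. Math.} 626 (2009), 1--37.

\bibitem{Ba} P.~P.~Barbassa. Baum--Bott residues and rational equivalence. arXiv:2611.36300.

\bibitem{BB} P.~Baum and R.~Bott. Singularities of holomorphic foliations. \emph{J. Differential Geom.} 7 (1972), 279--342.

\bibitem{BO} P.~Berthelot and A.~Ogus. \emph{Notes on crystalline cohomology}. Princeton University Press, 1978.

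\bibitem{Bo} R.~Bott. A residue formula for holomorphic vector-fields. \emph{J. Differential Geom.} 1 (1967), 311--330.

\bibitem{BCL} J.-P.~Brasselet, M.~Corr\^ea and F.~Louren\c{c}o. Residues for flags of holomorphic foliations. \emph{Adv. Math.} 320 (2017), 1158--1184.

\bibitem{BS} J.-P.~Brasselet and T.~Suwa. Nash residues of singular holomorphic foliations. \emph{Asian J. Math.} 4 (2000), 37--50.

\bibitem{CLLPT} D.~Cerveau, A.~Lins Neto, F.~Loray, J.~V.~Pereira and F.~Touzet. Complex codimension one singular foliations and Godbillon--Vey sequences. \emph{Mosc. Math. J.} 7 (2007), 21--54.

\bibitem{CR} A.~Chatzistamatiou and K.~R\"ulling. Higher direct images of the structure sheaf in positive characteristic. \emph{Algebra Number Theory} 5 (2011), 693--775.

\bibitem{CS} J.~Cheeger and J.~Simons. Differential characters and geometric invariants. In \emph{Geometry and topology}, Lecture Notes in Math. 1167, Springer, 1985, 50--80.

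\bibitem{Co} B.~Conrad. \emph{Grothendieck duality and base change}. Lecture Notes in Math. 1750, Springer, 2000.

\bibitem{CoSe} M.~Corr\^ea and J.~Seade. Transverse analytic envelopes and the Baum--Bott rationality conjecture. arXiv:2609.05197.

\bibitem{CoSu} M.~Corr\^ea and T.~Suwa. On functoriality of Baum--Bott residues. arXiv:2501.15133.

\bibitem{EZ} F.~El Zein. Complexe dualisant et applications \`a la classe fondamentale d'un cycle. \emph{M\'em. Soc. Math. France} 58 (1978).

\bibitem{J} N.~Jacobson. \emph{Lectures in abstract algebra, III}. Van Nostrand, 1964.

\bibitem{K1} N.~M.~Katz. Nilpotent connections and the monodromy theorem: applications of a result of Turrittin. \emph{Publ. Math. IH\'ES} 39 (1970), 175--232.

\bibitem{K2} N.~M.~Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). \emph{Invent. Math.} 18 (1972), 1--118.

\bibitem{L} J.~Lipman. \emph{Dualizing sheaves, differentials and residues on algebraic varieties}. Ast\'erisque 117, 1984.

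\bibitem{vdP} M.~van der Put. Differential equations in characteristic $p$. \emph{Compositio Math.} 97 (1995), 227--251.

\bibitem{Se} S.~Sert\"oz. Residues of singular holomorphic foliations. \emph{Compositio Math.} 70 (1989), 227--243.

\bibitem{Su} T.~Suwa. Residues of complex analytic foliation singularities. \emph{J. Math. Soc. Japan} 36 (1984), 37--45.

\bibitem{Z} M.~Zambon. Singular subalgebroids. With an appendix by I.~Androulidakis. arXiv:1805.02480.

\end{thebibliography}

\end{document}
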